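# Full-dimensional invariant tori of Sobolev regularity for the cubic Schrödinger equation on the square torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the defocusing cubic Schrödinger equation on the square torus of dimension $d\ge2$, with no potential or other external parameter. For every large $s$ we construct full-dimensional invariant tori on which the Fourier coefficients have size $|n|^{-s}$. In dimensions two and three, almost periodic solutions have positive probability for the Gaussian measure of covariance $(1-\Delta)^{-s}$, and they carry an absolutely continuous invariant measure. The proof combines a KAM scheme in sparse quasi-norms with a new way of modulating high frequencies through the actions of much lower modes.

## 1. Introduction

### 1.1. Context

This paper concerns the equation
$$i\partial_tu+\Delta u=|u|^2u,\qquad x\in\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d,\quad d\ge2. \tag{NLS}$$
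The linear flow fixes the modulus of each Fourier coefficient $u_n$, so every linear solution moves almost periodically on a torus. How much of this picture survives, for all times and in finite regularity? There are two classical forms of the question.

1. Are there invariant tori on which all modes are excited, with polynomially decaying amplitudes? Kuksin [Ku, Problem 7.1] asked this already in dimension one.
2. Can such motions be observed by drawing the initial datum at random? The standard law is the law $\mu_s$ of $\sum_n\langle n\rangle^{-s}g_ne^{in\cdot x}$, where the $g_n$ are independent standard complex Gaussians.

Over long finite times, most small solutions are known to be stable on the circle [Bo1, BFG]. Bernier and Camps [BC] proved this in any dimension, on flat tori whose geometry forbids nontrivial four-wave resonances. The square torus has many such resonances, and they transfer energy to high modes [CKSTT]. Chen [Ch] recently obtained arbitrarily small data on $\mathbb T^2$ whose $H^s$ norm tends to infinity.

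For infinite times, finite-dimensional tori are available [KP, PP, Wa]. After adding a random convolution potential, one also has full-dimensional tori [Bo2, Co, CWW], with amplitudes decaying faster than any power. On the circle they carry most small Gevrey data [BCGP], while Sobolev regularity has been reached for sparse sets of modes [BMP]. For non-integrable Schrödinger equations without external parameters, the results we know are one-dimensional. Bernier, Grébert and Robert [BGR] constructed infinite-dimensional tori on lacunary sets of modes. Bernier and Procesi [BP] constructed full-dimensional ones with super-exponentially decaying actions.

### 1.2. Main theorems and comments

By a *full-dimensional invariant torus* we mean an injective map $U$ on $\mathbb T^{\mathbb Z^d}$, continuous for the product topology, together with $\omega\in\mathbb R^{\mathbb Z^d}$, such that $t\mapsto U(\varphi-t\omega)$ solves (NLS) for every $\varphi$.

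**Theorem 1.1.** *Let $d\ge2$ and $s\ge s_0(d)$. Then (NLS) has a full-dimensional invariant torus, in $H^{s'}$ for every $s'<s-d/2$, such that*
$$C^{-1}\langle n\rangle^{-s}\le|U_n(\varphi)|\le C\langle n\rangle^{-s}$$
*for all $\varphi$ and all $n$ outside a finite set.*

**Theorem 1.2.** *Let $d\in\{2,3\}$ and $s\ge s_0(d)$. There is a union $\mathcal T$ of full-dimensional invariant tori of (NLS), compact in $H^{s'}$ for every $s'<s-d/2$, such that*
$$\mu_s(\mathcal T)>0.$$
*Moreover, $\mathcal T$ carries an invariant probability measure which is absolutely continuous with respect to $\mu_s$.*

Thus, with positive probability, the solution is almost periodic and bounded for all times in every Sobolev space that contains its datum.

#### 1.2.1. Comments about the literature

- As far as we know, polynomial decay on a full set of modes had not been obtained for any non-integrable Schrödinger equation, even with external parameters. Tong and Li [TL] showed that such tori need not persist under Bourgain's Diophantine condition alone. Our non-resonance conditions are instead chosen during the iteration.
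- Cascades such as those of [Ch] are not $\mu_s$-almost sure.
- On $\mathbb T^2$ the measure $\mu_s$ is quasi-invariant [TV]. Since $0<\mu_s(\mathcal T)<1$, it is not ergodic.

#### 1.2.2. Technical comments

- Our data are dominated by a plane wave, and $\mu_s(\mathcal T)$ is very small. We make no claim about most data.
- We use that the eigenvalues of $-\Delta$ are integers. The irrational tori of [BC] are not covered.
- The restriction $d\le3$ enters once, through $\sum\langle n\rangle^{-4}<\infty$.

### 1.3. Discussions on the proof

**Polynomial decay.** The usual schemes make Fourier tails small by giving up some decay at each step. With polynomial weights these losses are not summable. We measure Hamiltonians in an $\ell^\eta$ quasi-norm, with $\eta$ small. If each harmonic is resonant with probability at most $\varepsilon$, Markov's inequality shows that the resonant part typically has relative size about $\varepsilon^{1/\eta}$. It can then be left in the error.

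**Four-wave resonances.** On a resonant rectangle, the actions of the four modes detune the interaction by an amount no larger than the interaction itself. We use instead the actions of one or two much lower modes, which we call *probes*. They are far larger than the actions of the rectangle, and their effect on a divisor loses only a power of the frequency which is independent of $s$. To see that this effect does not vanish, we continue it analytically in the momentum of the probe and isolate a pole.

**Borrowed ideas.** The reduction near a plane wave follows [FGL]. Opening new modes at each step goes back to [Pö2]; see also [BGR]. Coefficients depending on the actions appear in [BFG], and our averaging step follows [Pö1]. Lemma 4.4 replaces the Töplitz–Lipschitz property of [EK]. Fractional moments of small denominators are familiar from [AM] and also occur in [TL]. In [Ch] a background solution is used to tune high frequencies into resonance, whereas we use it to detune them. The differential inequality of §7.2 is that of [Tz].

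### 1.4. Notations and functional setting

Functions are identified with their Fourier coefficients, and $\mathbb T^d$ has measure one. A Hamiltonian $H$ generates $i\dot u_n=\partial_{\bar u_n}H$. In analytic statements $u$ and $\bar u$ are independent variables.

For a finitely supported integer vector $\ell$, put $|\ell|=\sum|\ell_n|$ and $\pi(\ell)=\sum\ell_nn$. The coordinate vectors are $\mathbf 1_n$. A *harmonic* is an $\ell\ne0$ with $\sum\ell_n=0$ and $\pi(\ell)=0$.

Let $F$ be a power series in $(z_n,\bar z_n)$. Write its part of degree $m$ as a symmetric multilinear form, and let $f_m$ be the supremum of the moduli of its coefficients. The norm $|F|_\varrho=\sum f_m\varrho^m$ is submultiplicative and bounds $F$ on the $\ell^1$ ball of radius $\varrho$. If $F$ and $G$ each have a fixed momentum, the index contracted in their Poisson bracket is determined by the other indices. Hence
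$$|\{F,G\}|_\varrho\lesssim(\delta\delta')^{-1}|F|_{\varrho+\delta}|G|_{\varrho+\delta'}. \tag{1.1}$$

## 2. Reduction near a plane wave

### 2.1. Parameters

The constants are chosen in the following order.

- $C_0$ exceeds all the exponents written $O_d(1)$ in Sections 5 and 6. These depend on nothing but $d$.
- $t_0=1$, $t_{i+1}=2dt_i+4$, $D=1000\,t_{d+1}$, $A=10D$, $B=1000\,C_0D$ and $\eta=1/(4AD)$.
- $J_1$ is an integer with $D^{J_1-1}\ge12B$. The integer $J_2>J_1$ is fixed in §6.2, and $k_*=J_1+J_2$.
- $N$ is large. We put $N_k=N^{D^k}$, $K_k=N_k^{1/C_0}$ and $L_k=10^4A(2D)^k$. For $k>k_*$ and $j\ge k-J_2$ we then have $K_j\ge N_1$ and $L_k\le K_j^{1/4}$.
- $c,b\in\mathbb Z^d$, with $N_{k_*}<|c|<|b|/2$, are fixed in §6.1. We put $X_k=L_k(N_k+|b|+|c|)$.
- Finally $s$ is large, $\lambda=s^{10}$, and $r_k=N_k^{-s/B}$ for $k\ge1$. Thus $r_{k+1}=r_k^D$.

The symbol $o(1)$ refers to $s\to\infty$, uniformly in $k$ and in the modes. For instance $X_{k+1}=r_k^{-o(1)}$. Implicit constants do not depend on $N,b,c,k,s$ unless we say so.

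We substitute $u(t,x)=\lambda^{-1/2}e^{-ic\cdot x-i|c|^2t}\,\tilde u(t/\lambda,x+2ct)$ and drop the tilde. The Hamiltonian and the Gaussian variances become
$$H=\lambda\sum|n|^2|u_n|^2+\frac12\int|u|^4,\qquad a_n^2=\lambda\langle n-c\rangle^{-2s}.$$
The mode $0$ will carry almost all the mass. The other modes are sorted into generations: $g(b)=1$, and otherwise $g(n)$ is the least $k\ge2$ with $|n-c|\le N_k$. We set
$$S_k=\{n\ne0:\ g(n)\le k\},\qquad[\ell]=\prod_{n\neq0}r_{g(n)}^{-|\ell_n|}.$$

### 2.2. The law of the internal parameters

The parameters are the mass and the actions, $\xi=(M,(I_n)_{n\ne0})$. We give them a product law $\nu$, with $M$ uniform on $[1,2]$. Below, $\alpha\approx x$ means that $\alpha$ is the power of two in $(x/2,x]$.

Take $\alpha_b\approx r_1^{20}$, and $\alpha_n\approx N_1^{-s}$ for $|n-c|\le N_1$. For these modes $I_n$ is uniform on $[\alpha_n/2,\alpha_n]$. For the others we allow two choices:

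- **(U)** $I_n$ is uniform on $[\alpha_n/2,\alpha_n]$, with $\alpha_n\approx a_n^2$;
- **(G)** $I_n$ is exponential with mean $a_n^2$, conditioned on $I_n\le\alpha_n\approx a_n^2\log^2|n-c|$.

In both cases
$$\alpha_n\le r_{g(n)}^{20},\qquad\text{and}\qquad\alpha_n\le\max(|n-c|,N_1)^{-s}\ \text{ if }n\ne b. \tag{2.1}$$
A *cube of level $k\ge1$* is a product of dyadic intervals of length $\delta_k\approx r_k^{1/4}/100$ which has positive measure. In each cube we pick a *centre* in $\operatorname{supp}\nu$. The only cube of level $0$ is the whole space.

### 2.3. The initial normal form

We shall need the response of the frequencies to a change of Hamiltonian. We therefore treat $H+W$, where $W$ is an arbitrary small gauge and translation invariant power series, with norm $\|W\|=|W|_{20}$. Parameters will be selected only at $W=0$.

Use the symplectic coordinates $u_0=e^{i\theta}(M-\sum|v_n|^2)^{1/2}$ and $u_n=e^{i\theta}v_n$. Nothing depends on $\theta$, and
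$$H=\frac{M^2}2+\sum_{n\neq0}\Big[(\lambda|n|^2+M)|v_n|^2+\frac M2(v_nv_{-n}+\bar v_n\bar v_{-n})\Big]+\sqrt M\int|v|^2(v+\bar v)+O(v^4). \tag{2.2}$$
By conservation of momentum, $H+W$ has no linear term in $v$, and its quadratic part couples only $n$ and $-n$. Each such block is diagonalized by the time-one map $\Phi^0$ of
$$\chi^0=\sum(\beta_nv_nv_{-n}+\beta_n'\bar v_n\bar v_{-n}),\qquad\beta_n,\beta_n'=O(\lambda^{-1}|n|^{-2}).$$
This gives
$$(H+W)\circ\Phi^0=h^0+\sum\Omega_n^0|v_n|^2+Q^0,$$
where $Q^0$ has order three and $|Q^0|_{r_0}\le1$ for an absolute constant $r_0$. The functions $h^0$ and $\Omega_n^0-\lambda|n|^2$ are bounded and analytic for $M$ near $[1,2]$ and $\|W\|<r_0$. At $W=0$,
$$\Omega^0_n=\sqrt{\lambda^2|n|^4+2\lambda M|n|^2}. \tag{2.3}$$

## 3. Normal form with internal parameters

### 3.1. Sparse norms

At step $k\ge1$, write $r=r_k$. The modes of $S_k$ are *tangential*, with $I_n=|v_n|^2$. The other variables $v_n$ are *normal* and are denoted $z_n$.

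Given a cube of level $k$ with centre $\xi^*$, and $\tau\in[0,1]$, let $\mathcal O(\tau)$ be the complex domain
$$|M-M^*|,\ \|W\|,\ |I_n-I_n^*|<(1-\tfrac\tau2)r^{1/4}\quad(g(n)<k),\qquad|I_n|<(1-\tfrac\tau2)r^{2.05}\quad(g(n)=k).$$
A mode of generation $g\le k$ receives the radius
$$\rho_n(\tau)=r_g^{\,1+(1-2^{g-k-\tau})/100}\in[r_g^{1.01},r_g].$$
The radii at $\tau=1$ are those of the next step at $\tau=0$. By (2.1), $|I_n|\le\rho_n^2$ on $\mathcal O(\tau)$.

Our Hamiltonians have zero momentum. We expand them as $F=\sum_{\ell\in\mathbb Z^{S_k}}v^\ell F_\ell(M,I,W;z)$, where $v^\ell=\prod v_n^{\ell_n^+}\bar v_n^{\ell_n^-}$, and we put
$$\langle F\rangle_\ell=\prod_n\rho_n(\tau)^{|\ell_n|}\ |F_\ell|_{(1-\tau/2)r},\qquad\|F\|_\tau=\Big(\sum_\ell\langle F\rangle_\ell^\eta\Big)^{1/\eta}.$$
Here the suprema of the coefficients are also taken over $\mathcal O(\tau)$. The quantity $\|\cdot\|_\tau^\eta$ is subadditive, and $\sum_\ell\langle F\rangle_\ell\le\|F\|_\tau$.

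Let $\mathcal L_k$ be the set of $\ell\in\mathbb Z^{S_k}$ such that
$$\sum_{g(n)=g}|\ell_n|\le10^3A(2D)^{k-g}\qquad\text{for all }g\le k. \tag{3.1}$$
It contains every $\ell$ with $[\ell]\le r^{-A}$, and its elements satisfy $|\ell|\le L_k-2$. If $\ell\notin\mathcal L_k$, then $\langle F\rangle_\ell$ gains a factor $r^{2A}$ when $\tau$ goes from $1/2$ to $1$.

A harmonic is *$k$-relevant* if its tangential part lies in $\mathcal L_k$ and its normal part has length at most two.

**Lemma 3.1.** *Let $\chi$ be supported on $\mathcal L_k$, and let $\tau'-\tau\ge1/(8A)$. Then*
$$\|\operatorname{ad}_\chi^iF/i!\|_{\tau'}\le(r^{-2.1}\|\chi\|_\tau)^i\|F\|_\tau.$$
*This remains true if all suprema are taken over a disjoint union of domains.*

*Proof.* Up to a constant factor, the tangential part of $\{v^\ell F,v^{m}G\}$ is
$$v^\ell v^m\sum_n\Big[\frac{\ell_n^+m_n^--\ell_n^-m_n^+}{I_n}FG+\ell_nF\,\partial_{I_n}G-m_nG\,\partial_{I_n}F\Big].$$
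The product $v^\ell v^m$ equals $v^{\ell+m}$ times a monomial in $I$, and this monomial contains $I_n$ whenever the first numerator is nonzero. Moreover $\rho_n(\tau+\delta)\le e^{-2^{-k}\delta}\rho_n(\tau)$.

By Cauchy's estimates and (1.1), the sequence $\langle\{F,\chi\}\rangle$ is therefore bounded by $C2^kL_kr^{-2.05}\delta^{-1}\,\langle F\rangle*\langle\chi\rangle$. Here $F$ loses a width $\delta$ and $\chi$ loses the fixed width $(\tau'-\tau)/2$. Since $\ell^\eta$ is a convolution algebra, it suffices to iterate with $\delta=(\tau'-\tau)/(2i)$ and to use $i^i\le e^ii!$. ∎

### 3.2. Statement

A normal form $Z^k=h^k(M,I,W)+\sum_{g(n)>k}\Omega^k_n(M,I,W)|z_n|^2$ has the frequencies
$$\omega^k_0=\partial_Mh^k,\qquad\omega^k_n=\partial_{I_n}h^k+\omega_0^k\quad(n\in S_k),\qquad\omega^k_n=\Omega_n^k+\omega_0^k\quad(g(n)>k).$$

**Theorem 3.2.** *For each $k\ge1$ there is a family of* admissible *cubes of level $k$, each contained in an admissible cube of level $k-1$. For each of them there is a symplectic map $\Phi^k=\Phi^{k-1}\circ\phi^k$ such that $(H+W)\circ\Phi^k=Z^k+R^k+Q^k$ and:*

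1. *$\|R^k\|_1\le r_k^A$, while $Q^k$ has order three in $z$ and $\|Q^k\|_1\le1$.*
2. *$\sup_n|\omega_n^k-\omega_n^{k-1}|\le r_k^{0.8}$ on $\mathcal O(1)$.*
3. *$\phi^k$ is a product of $4A$ time-one maps. Each generator is obtained from a function $P$ with $\|P\|_1\le2r_k^{2.9}$ by keeping some monomials with $k$-relevant harmonics $\ell$ and dividing them by their divisors. These have modulus at least $r_k^{0.1}$ and equal $\lambda\sum\ell_n|n|^2+O(L_k)$.*
4. *If $\ell$ is $k$-relevant and its tangential part $\ell'$ satisfies $[\ell']\le r_k^{-A}$, then $|\omega^k\cdot\ell|\ge r_k^{0.1}$ on $\mathcal O(1)$.*
5. *No cube is discarded for $k\le k_*$. For $k>k_*$ the cubes discarded at level $k$ have total measure at most $r_{k-1}^{1/2}$.*

The following estimate is proved in Section 6. Its proof uses Theorem 3.2 only at levels below $k$.

**Proposition 3.3.** *Fix an admissible cube of level $k-1$ and $\ell'\in\mathcal L_k$. Consider the event that some $k$-relevant harmonic $\ell$ with tangential part $\ell'$ satisfies $|\omega^{k-1}\cdot\ell|<3r_k^{0.1}$ at $W=0$. Its conditional probability in the cube is $0$ if $k\le k_*$, and at most $r_{k-1}$ otherwise.*

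### 3.3. Proof of Theorem 3.2

Fix an admissible cube of level $k-1$, and call its subcubes of level $k$ its children. Put $r=r_k$. In Steps 1 and 2, norms are taken over the union of the domains of all the children.

*Step 1: Opening the new modes.* Reduce the normal radius to $r^{0.99}$. The function $P=R^{k-1}+Q^{k-1}$ then has norm at most $r^{2.96}$.

Let $n_k=r^{-o(1)}$ be the number of modes of generation $k$. Expand each $P_\ell$ in these variables. Since $r+2n_kr^{0.995}\le r^{0.99}$, the multinomial formula bounds the coefficient of a monomial of degree $i$, in the norm $|\cdot|_r$, by $r^{-0.995i}|P_\ell|_{r^{0.99}}$. Summing $\eta$-th powers costs a factor $(1-r^{0.005\eta})^{-2n_k}\le2$. Hence $\|P\|_0\le r^{2.9}$.

*Step 2: Averaging.* On the domain of a child, the divisor of $Z=Z^{k-1}$ attached to a relevant harmonic $\ell$ is within $r^{0.2}$ of the value of $\omega^{k-1}\cdot\ell$ at the centre and $W=0$. Call $\ell'\in\mathcal L_k$ *resonant* for this child if one of these central values, with tangential part $\ell'$, has modulus below $2r^{0.1}$.

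Let $\Pi$ select the monomials of degree at most two in $z$ whose harmonic is relevant and has a non-resonant tangential part. Start from $P_0=P$. Division by the divisors gives $\chi_i$ such that
$$\{Z,\chi_i\}=-\Pi P_i+\sum_n|z_n|^2\{\Omega^{k-1}_n,\chi_i\},\qquad\|\chi_i\|\le r^{-0.1}\|\Pi P_i\|.$$
The sum over $n$ has norm at most $r\|\chi_i\|$, because $|\partial_I\Omega_n^{k-1}|\lesssim r_{k-1}^{-3}$. By Lemma 3.1, the flow of $\chi_i$ turns $Z+P_i$ into $Z+P_{i+1}$, with
$$\|P_{i+1}-(1-\Pi)P_i\|\le r^{1/2}\|\Pi P_i\|.$$
After $4A$ steps we reach, at $\tau=1/2$, a function $P'$ with $\|P'\|\le2r^{2.9}$ and $\|\Pi P'\|\le r^{2A}$.

*Step 3: Selection.* The numbers $m_\ell=\langle P'\rangle_\ell+[\ell]^{-1}$ do not depend on the child, and $\sum m_\ell^\eta\le3$. Declare a child admissible if
$$\sum_{\ell\text{ resonant}}m_\ell^\eta\le3r^{2A\eta}.$$
For $k\ge2$ we have $r^{2A\eta}=r_{k-1}^{1/2}$. Proposition 3.3 and Markov's inequality give (5). In an admissible child, a resonant $\ell$ has $[\ell]>r^{-A}$.

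Let $Q^k$ be the part of $P'$ of order three in $z$. Among the other terms, add to $Z$ those which depend only on the actions, and call the rest $R^k$. This rest consists of $\Pi P'$, resonant terms, and terms with $\ell\notin\mathcal L_k$. Each of the three is $O(r^{2A})$ at $\tau=1$, which gives (1). Cauchy's estimates give (2), and then (4). Property (3) holds by construction. ∎

## 4. Approximate invariant tori

In Sections 4 and 5 we fix an admissible cube of level $j\ge1$, and write
$$r=r_j,\qquad K=K_j,\qquad w=r^{100},\qquad\Phi=\Phi^j,\qquad\omega=\omega^j.$$

### 4.1. Basic estimates

A *test point* is a real $(M,(I_n)_{n\in S_j})$ within distance $w$ of the cube, with $0\le I_n\le2r_{g(n)}^{20}$. We put $I_0=M-\sum I_n$ and call $\mathcal E=\{n:I_n>0\}$ the *excited set*.

Let $e_\ell=e^{i\ell\cdot\varphi+i\pi(\ell)\cdot x}$, and abbreviate $e_n=e_{\mathbf 1_n}$. A *torus* is a series $U=\sum\hat U(\ell)e_\ell$ over the $\ell$ supported in $\mathcal E$ with $\sum\ell_m=1$. We define
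$$\|U\|_{\mathcal A_t}=\sum|\hat U(\ell)|[\ell]^t\quad(0\le t\le2),\qquad\mathcal I_m(U)=\sum\ell_m|\hat U(\ell)|^2,$$
$$\mathcal F(U,\omega)=\mathcal D_\omega U+\lambda\Delta U-|U|^2U-\partial_{\bar u}W(U),\qquad\mathcal D_\omega e_\ell=(\omega\cdot\ell)e_\ell .$$
The function $U(\varphi-t\omega)$ is a solution exactly when $\mathcal F=0$. Hamiltonian flows preserve the action integrals $\mathcal I_m$, and they transport $-i\mathcal F$ by their differential. For real $W$, the linearization $\mathcal L=d_U\mathcal F$ is symmetric for the real $L^2$ product in $(\varphi,x)$.

For $n\notin\mathcal E$ we also use variations involving the additional angle $\varphi_n$, with $\ell_n=\pm1$. The mode $n$ is then omitted from the weight $[\ell]$. Put
$$V=\sum_{m\in\mathcal E}\sqrt{I_m}\,e_m,\qquad U=\Phi(V),\qquad\psi_n=d\Phi(V)e_n .$$

**Lemma 4.1.** *At a test point, for $\|W\|\le w$, the following hold.*

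(a) *$\Phi$ is analytic on the ball of radius $r^{1.1}$ about $V$ in $\mathcal A_t$. On it $\|\phi^j-\mathrm{Id}\|\le r^{1.7}$ and $\|d\Phi-\mathrm{Id}\|=o(1)$. The same holds pointwise in $\ell^1$. Also $U=\sqrt M\,e_0+o(1)$ in $\mathcal A_t$.*

(b) *$\mathcal F(U,\omega)$ and $\mathcal L\psi_n$ are $O(r^{A-10})$ in $\mathcal A_0$.*

(c) *At $W=0$, the derivatives $\partial_WU$ (in $\mathcal A_2$), $\partial_W\omega_n$ and $\partial_W^2\omega_n$ are $O(1)$. Moreover*
$$\partial_W\omega_n\Big[\sum_mG_m|u_m|^2\Big]=G_n+o(1)\sup|G_m|. \tag{4.1}$$

(d) *A harmonic $\ell$ supported in $\mathcal E$ with $[\ell]\le r^{-A}$ satisfies $|\omega\cdot\ell|\ge\frac12[\ell]^{-0.1}$.*

*Proof.* Consider a generator of step $i\le j$ on the ball of radius $r_i^{1.05}$ about $V$. On this ball the old actions and $M$ move by $O(r_i^{1.05})$ in total, and those of generation $i$ by $O(r_i^{2.1})$. The Taylor series of the coefficients therefore converge in the weighted Wiener algebra. By Theorem 3.2(3), the vector field is $O(r_i^{1.75})$. By Cauchy's estimate its differential is $O(r_i^{0.7})$ on half the ball. Since $d\Phi^0=\mathrm{Id}+O(1/\lambda)$, we obtain (a).

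In the new variables, $V$ and $e_n$ are exact solutions for $Z^j+Q^j$ and for its linearization. So (b) follows from the bound on $R^j$.

For (c), the claims hold at level $0$ by §2.3. Step $i$ changes $U$ and $\omega$ by $O(r_i^{0.8})$, analytically for $\|W\|<r_i^{1/4}/2$. Hence
$$\text{step }i\text{ changes their derivatives of order}\le2\text{ in }W\text{ by }O(r_i^{0.3}). \tag{4.2}$$
The same bound holds for the derivatives of $\omega$ in $M$ and in the actions of generation below $i$.

For (d), let $i$ be the first level at which all modes of $\ell$ lie in $S_i\cup\{0\}$ and $[\ell]\le r_i^{-A}$. Then $[\ell]\ge r_i^{-1}$, and we apply Theorem 3.2(4) and (2). ∎

### 4.2. Rigidity

The next lemma allows us to compute frequencies on any good approximate torus.

**Lemma 4.2.** *Let $W$ be real with $\|W\|\le w$, and suppose that $I_m\ge w^2$ on $\mathcal E$. Let $U'$ be a torus with $\mathcal I_m(U')=I_m$, and let $\omega'\in\mathbb R^{\mathcal E}$. Assume*
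$$\|U'-U\|_{\mathcal A_0}\le w/4,\qquad\|U'-U\|_{\mathcal A_1}\le r^{10},\qquad\|\mathcal F(U',\omega')\|_{\mathcal A_0}\le r^{990}.$$

(a) *Then $\omega'_m=\omega_m+O(r^{800})$ for $m\in\mathcal E$.*

(b) *Let $n\notin\mathcal E$, and let $\mathcal L'$ be the linearization at $(U',\omega')$, with frequency $\omega_n$ for $\varphi_n$. There is $\psi^*=\psi_n+O(r^{90})$ with $\mathcal L'\psi^*=O(r^{700})$.*

(c) *If $\psi'=e_n+o(1)$ solves this linearized equation up to $O(r^{700})$ with a frequency $\omega_n'$ in place of $\omega_n$, then $\omega_n'=\omega_n+O(r^{700})$.*

*Proof.* Let $\tilde V=\Phi^{-1}(U')$, with spatial Fourier components $\tilde V_m(\varphi)$. Let $J=(|\tilde V_m|^2)_m$, and let $V^\perp$ collect the components with $m\notin\mathcal E$. In $\mathcal A_0$ we have $\|\tilde V-V\|\le w/3$ and
$$\mathcal D_{\omega'}\tilde V_m=\varpi_m(J)\tilde V_m+O(r^{-5}\|V^\perp\|^2+r^{990}), \tag{4.3}$$
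where the error is summed over $m$. The functions $\varpi_m=\partial Z^j/\partial J_m$ are real and $r^{-5}$-Lipschitz, and $\varpi_m(I)=\omega_m$.

For $m\in\mathcal E$, the coefficient of $e_m$ in $\tilde V$ has modulus at least $\|\tilde V_m\|/2\ge w/3$. Taking this coefficient in (4.3) gives $|\omega'_m-\omega_m|\le r^{90}$. So Theorem 3.2(4) remains valid for $\omega'$, up to a factor two. In the divisions below, the terms with $[\ell]>r^{-1000}$ are bounded instead by the $\mathcal A_1$ norm.

For $m\notin\mathcal E$, the divisors in (4.3) belong to the harmonics $\ell-\mathbf 1_m$. Absorbing the quadratic term, we get $\|V^\perp\|\le r^{989}$. Since $\varpi_m$ is real, $\mathcal D_{\omega'}J=O(r^{989})$. Thus $J$ equals its mean $\bar J$ up to $r^{988}$.

Now replace $J$ by $\bar J$ in (4.3) and divide again. We find $\tilde V=\sum_{m\in\mathcal E}\gamma_me_m+O(r^{980})$ for some constants $\gamma_m$. Invariance of the action integrals gives $|\gamma_m|^2=I_m+O(r^{979})$. The coefficient of $e_m$ in (4.3) now yields (a).

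We have also shown that $U'=\Phi(V')+O(r^{800})$, where $V'=V+O(w)$ is a rotation of $V$. Then $\psi^*=d\Phi(V')e_n$ satisfies (b). For (c), pair the equation of $\psi'$ with $\psi^*$ and use the symmetry of $\mathcal L'$. ∎

Given $\xi\in\operatorname{supp}\nu$ in the cube, let $\xi^\flat$ be the test point obtained by setting to zero all actions below $w^2$. This changes the derivatives of $\omega$ of order at most two by $O(w)$. By (2.1), the excited modes of $\xi^\flat$ other than $0$ and $b$ satisfy $|m-c|\le K^{1/4}$.

Let $\mathcal M=\sum|u_m|^2$. Adding $t\mathcal M$ to a Hamiltonian shifts all frequencies of a torus by $t$. Lemma 4.2 therefore gives, at $\xi^\flat$,
$$\omega_n(W+t\mathcal M)=\omega_n(W)+t+O(r^{700})\qquad\text{for real }t,W\text{ of size }O(w^2). \tag{4.4}$$

**Lemma 4.3.** *At $\xi^\flat$ and $W=0$,*
$$\partial_W\omega_n[|u_m|^2]=\delta_{nm}+o(1)\,\big(1+\operatorname{dist}(m,\{0,n,-n\})\big)^{-3d}+O(r).$$

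*Proof.* Suppose that the distance exceeds $X_i$ for some $1\le i\le j$. Work at level $i$, with the truncation of that level. The components of $U$ and $\psi_n$ on the mode $m$ involve only weights above $r_i^{-1000}$, so they are $O(r_i^{1000})$. Hence $U$ and $\psi_n$ remain approximate solutions for $W=r_i^{200}|u_m|^2$.

By Lemma 4.2, the derivative at level $i$ is $O(r_i^{100})$. By (4.2), it is at most $r_i$ at level $j$. Since $r_iX_{i+1}^{3d}=o(1)$, the claim follows for distances above $X_1$. For smaller distances use (4.1). ∎

### 4.3. Very high frequencies

For $n\in\mathbb Z^d$, let $\Lambda_i(n)$ be the span of the $m\in\mathbb Z^d$ with $|m|\le X_{j+1}$ and $|n\cdot m|\le r^{-t_i}$. Let $i\le d$ be the first index with $\Lambda_i=\Lambda_{i+1}$. The *type* of $n$ consists of $i$, the space $\Lambda=\Lambda_i$, and the restriction of $m\mapsto n\cdot m$ to $\Lambda$. There are at most $r^{-dt_i-o(1)}$ types of index $i$.

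**Lemma 4.4.** *Let $W=0$ and $|h|\le X_{j+1}$. At any test point, $\omega_{n+h}-\lambda|n+h|^2$ varies by $O(r^{t_{i+1}})$ as $n$ runs through a type of index $i$ with $n+h\notin S_j\cup\{0\}$.*

*Proof.* If $\Lambda=\mathbb R^d$, the type has one element. Otherwise $|n|\ge r^{-t_{i+1}}$. Put $n'=n+h$.

Consider the coefficients of $\psi_{n'}$ of index $-\mathbf 1_{n'}+\ell$, and those of index $\mathbf 1_{n'}+\ell$ with $\pi(\ell)\notin\Lambda$. Each has either a weight or a divisor above $r^{-t_{i+1}}$. By Lemma 4.1, their moduli sum to $O(r^{t_{i+1}})$.

The other coefficients form a vector in $\ell^2(\{\ell:\sum\ell_m=0,\ \pi(\ell)\in\Lambda\})$. Up to $O(r^{t_{i+1}})$, it is an eigenvector, with eigenvalue $\omega_{n'}-\lambda|n'|^2$, of the symmetric operator
$$\operatorname{diag}\big(2\lambda\,n'\cdot\pi(\ell)+\lambda|\pi(\ell)|^2-\omega\cdot\ell\big)+2\,\widehat{|U|^2}*\ .$$
This operator depends only on the type and on $h$. Two such vectors have scalar product $1+o(1)$, so pairing them proves the claim. ∎

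## 5. Response of the frequencies to probes

We work at a point $\xi^\flat$. The probes $p,q$ are distinct unexcited modes of $S_j$. We write $\partial_p=\partial_{I_p}+\partial_M$, which is the derivative at fixed $I_0$.

### 5.1. Elimination of the fast modes

Consider the cubic equation on the lattice $\mathbb Z^d\times\mathbb Z^2$, with linear frequencies $\lambda|m+\alpha_1p+\alpha_2q|^2$ at $(m,\alpha)$. The map $(m,\alpha)\mapsto m+\alpha_1p+\alpha_2q$ sends its solutions to solutions of our equation. We denote by $u$ the variables with $\alpha=0$, by $w_1,w_2$ those at $(0,(1,0))$ and $(0,(0,1))$, and by $y$ all the others.

Take a monomial whose only $y$-factor is $\bar y_{m,\alpha}$. Its divisor is $\lambda\mathfrak d$, where
$$\mathfrak d_{\alpha,m,e}(p,q)=\alpha_1|p|^2+\alpha_2|q|^2+e-|m+\alpha_1p+\alpha_2q|^2,$$
and $(m,e)$ is the signed sum of the pairs $(m',|m'|^2)$ over its $u$-factors. Given a symmetric finite set $\Gamma\subset\mathbb Z^d\times\mathbb Z$, we *select* these monomials and their conjugates when $(m,e)\in\Gamma$ and $|\alpha|\le20$. Put
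$$G(n;p,q)=\frac2{(n-p)\cdot(p-q)}-\frac2{(n-q)\cdot(p-q)}-\frac2{(n-p)\cdot(n-q)}.$$

**Lemma 5.1.** *Suppose that $|\mathfrak d|\ge\Delta\ge K$ for all selected divisors, and let $\epsilon=1/(\lambda\Delta)$. There is a product of Hamiltonian flows $\Psi=\mathrm{Id}+O(\epsilon)$, fixing the subspace $w_1=w_2=y=0$, after which the selected terms have norm at most $\Delta^{-s}$. The terms independent of $y$ are*
$$H(u)+\mathsf W(|w_1|^2,|w_2|^2;u).$$
*Modulo terms independent of $u$, the derivatives of $\mathsf W$ at $w_1=w_2=0$ satisfy*
$$\partial_i\mathsf W=2\mathcal M+O(\epsilon),\qquad\partial_1\partial_2\mathsf W=\lambda^{-1}\sum_{(m,|m|^2)\in\Gamma}G(m;p,q)|u_m|^2+O(s^2\epsilon^2).$$
*The estimates hold in $|\cdot|_{40}$. Everything is holomorphic in complex $(p,q)$ where the hypothesis holds.*

*Proof.* Remove the selected quartic terms by a generator of size $O(\epsilon)$, passing from radius $100$ to radius $80$. This creates sextic terms $O(\epsilon)$ and higher terms $O(\epsilon^2)$. Remove the selected terms $\lceil s\rceil$ more times, losing a width $1/s$ each time. By (1.1), each step gains a factor $Cs^2\epsilon\le1/\Delta$, and together these steps change the unselected terms by $O(s^2\epsilon^2)$.

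Conservation of the momentum $\alpha$ has two consequences. The generators have degree at least two in $(w_1,w_2,y)$, and the terms without $y$ depend on $w_i$ only through $|w_i|^2$.

The sextic term $|w_1|^2|w_2|^2|u_m|^2$ comes from the three monomials $2\bar w_1w_2u_m\bar y$, $2w_1\bar w_2u_m\bar y$ and $2w_1w_2\bar u_m\bar y$. Each contributes $4/(\lambda\mathfrak d)$, and the sum is $G/\lambda$. ∎

With a single probe we use the same construction on $\mathbb Z^d\times\mathbb Z$.

Let $\Gamma_n$ be the set of sums $\sum_a\pm(\pi(\ell^a),|\pi(\ell^a)|^2)$, where the $\ell^a$ are supported in $(\mathcal E\cup\{n\})\setminus\{0\}$ and $\sum_a|\ell^a|\le L_j$. Each $\pi(\ell^a)$ has the form $i_1c+i_2b+i_3n+h$, where $|i|+|h|\le K$. The sum is determined by the first and second signed moments of the vectors $(i,h)$. Therefore
$$\#\Gamma_n\le K^{O_d(1)},\qquad\text{uniformly in }n,b,c. \tag{5.1}$$

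Fix amplitudes $w_1,w_2\in\{0,w\}$, and let $W=\mathsf W(w_1^2,w_2^2;\cdot)-\mathsf W(w_1^2,w_2^2;0)$. Let $U^W$ and $\omega'$ be the torus and the frequencies of $H+W$ at $\xi^\flat$. Let $\omega'_p,\omega'_q$ be the means of $\partial_1\mathsf W$ and $\partial_2\mathsf W$ on $U^W$. Solve
$$\omega'\cdot\partial_\varphi\vartheta_i=\partial_i\mathsf W(U^W)-\text{mean}$$
on the harmonics with $[\ell]\le r^{-1000}$. Since $\mathcal M(U^W)$ is constant, Lemma 4.1(d) gives $\|\vartheta_i\|_{\mathcal A_1}=O(\epsilon+w^2)$. We define $U'$ as the image in the original lattice of
$$\Psi\big(U^W,\ w_1e^{i(\varphi_p+\vartheta_1)},\ w_2e^{i(\varphi_q+\vartheta_2)},\ y=0\big). \tag{5.2}$$

**Lemma 5.2.** *Assume the hypothesis of Lemma 5.1, with $\Gamma\supset\Gamma_0$. Let $\xi'$ be obtained from $\xi^\flat$ by giving the probes the actions $w_1^2,w_2^2$, at fixed $I_0$. Then $(U',\omega')$ satisfies the hypotheses of Lemma 4.2 for $H$ at $\xi'$. If $n\ne p,q$ and $\Gamma\supset\Gamma_n$, then*
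$$\omega_n(\xi';0)=\omega_n(\xi^\flat;W)+O(r^{700}).$$

*Proof.* The action integrals are correct, because $\partial_\varphi\vartheta_i$ has mean zero. Both $U'$ and the torus at $\xi'$ equal $U(\xi^\flat)+w_1e_p+w_2e_q+o(w)$ in $\mathcal A_0$. They differ by $O(w/r)$ in $\mathcal A_1$.

We now estimate the residual before applying $\Psi$. The terms without $y$ leave an error $O(r^{1000})$, by construction. Those of order two in $y$ contribute nothing. The selected terms are at most $K^{-s}\le r^{1000}$.

There remain the unselected terms linear in $y$. If $|\alpha|>20$, they contain $w^{21}$. Otherwise, expand their $u$-factors in Fourier series. A product whose total weight is at most $r^{-1000}$ has $(m,e)\in\Gamma_0$, so it does not occur. The other products sum to $O(r^{1000})$, since $U^W$ is bounded in $\mathcal A_1$.

This proves the first claim, and the second for $n\in\mathcal E$. For $n\notin\mathcal E$, replace $V$ by $V+\tau e_n$ in the construction and differentiate at $\tau=0$. The new divisors in the equation for $\vartheta_i$ are covered by Theorem 3.2(4). The argument above applies with $\Gamma_n$ in place of $\Gamma_0$. We obtain a function $\psi'$ as in Lemma 4.2(c). ∎

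### 5.2. Two probes

**Proposition 5.3.** *Under the hypothesis of Lemma 5.1, if $\Gamma\supset\Gamma_n$ and $n\neq p,q$, then*
$$\lambda\,\partial_p\partial_q\omega_n=\partial_W\omega_n\Big[\sum_{(m,|m|^2)\in\Gamma}G(m;p,q)|u_m|^2\Big]+o(\Delta^{-2})+O(r).$$

*Proof.* Take the mixed difference of Lemma 5.2 over $(w_1,w_2)\in\{0,w\}^2$. Remove the multiples of $\mathcal M$ by (4.4), and divide by $w^4$. This gives
$$\partial_p\partial_q\omega_n=\partial_W\omega_n[\partial_1\partial_2\mathsf W]+\partial_W^2\omega_n[\partial_1\mathsf W-2\mathcal M,\ \partial_2\mathsf W-2\mathcal M]+O(w).$$
Lemmas 4.1(c) and 5.1 conclude the proof, since $\lambda s^2\epsilon^2=o(\Delta^{-2})$. ∎

### 5.3. One probe with complex momentum

Assume that $K\ge|b|^4$, so that all excited modes have length at most $2K^{1/4}$. Let $\zeta$ be a unit vector with $|\zeta\cdot m|\ge K^{-d-1}$ for $0<|m|\le K$, and put $R=K^{d+4}$. We take $p=x\zeta$.

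Fix $n\notin\mathcal E$. For signs $\iota,\iota'$, and for $\ell$ supported in $\mathcal E$ with $\sum\ell_m=1-\iota-\iota'$ and $[\ell]\le r^{-1000}$, define the polynomial in $x$
$$\mathfrak d_{\iota,\iota',\ell}(x)=\lambda^{-1}\big(\iota\omega_n+\iota'(\lambda x^2+2M)+\omega\cdot\ell\big)-\big(\iota n+\iota'x\zeta+\pi(\ell)\big)^2 .$$
Let $\Delta_n(x)$ be the smallest modulus of these polynomials at $x$.

**Proposition 5.4.** *There are a constant $\gamma_n$, a function $h_n$ holomorphic and $O(1)$ on $\{|x|\ge R\}$, and a function $f_n$ holomorphic on $\{|x|\ge R,\ \Delta_n\ge1\}$, such that*
$$\lambda\,\partial_p\omega_n=\gamma_n+h_n(x)+f_n(x)+O(r)$$
*whenever $x$ lies in the latter set and $p=x\zeta\in S_j\setminus\{n\}$. Moreover*
$$f_n(x)=\sum\frac{\sigma_{\iota,\iota',\ell}}{\mathfrak d_{\iota,\iota',\ell}(x)}+O\Big(\frac R{|x|\Delta_n}+\frac1{\Delta_n^2}\Big), \tag{5.3}$$
*where the weights $\sigma$ are nonnegative and bounded, and*
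$$\sigma_{1,-1,\mathbf 1_0}=4M+o(1),\qquad\sum_{[\ell]>1}[\ell]\,\sigma_{\iota,\iota',\ell}=o(1). \tag{5.4}$$

*Proof.* Take $\Gamma=\{|m|\le K,\ |e|\le K^2\}$, which contains $\Gamma_0$. The selected divisors are $\alpha(1-\alpha)x^2-2\alpha x\,m\cdot\zeta+e-|m|^2$, with $m\ne0$ if $\alpha=1$. For complex $|x|\ge R$ they have modulus at least $|x|K^{-d-1}$.

Expand (5.2) as $U'=U+wU_1+w^2U_2+\dots$, and write $\omega'=\omega+w^2\dot\omega+\dots$ on $\mathcal E$. The coefficients are holomorphic for $|x|\ge R$. By Lemmas 4.1(c) and 5.1,
$$U_1=e_p+O\big(R/(\lambda|x|)\big),\qquad U_2,\ \dot\omega=\text{constant}+O(1/\lambda).$$
The bounds on $U_1,U_2$ hold in $\mathcal A_1$, with the mode $p$ omitted from the weight.

Let $F(u)=|u|^2u$, and put $\Xi=F''(U)[U_1,\psi_n]$. On the span of the indices $\iota\mathbf 1_n+\iota'\mathbf 1_p+\ell$, the operator $\mathcal L$ is $\operatorname{diag}(\lambda\mathfrak d)$ plus a bounded operator. If $\Delta_n\ge1$, a Neumann series gives $\psi^1$ in this span with $\mathcal L\psi^1=\Xi+O(r^{1000})$.

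Let $\mathcal N e_\ell=\ell_ne_\ell$. At a lattice point $p$, the operator $\mathcal L'$ of Lemma 4.2 satisfies
$$w^{-2}\mathcal L'(\psi_n+w\psi^1)=(\partial_p\omega_n)\mathcal N\psi_n-F''[U_1,\psi^1]+\Big(\mathcal D_{\dot\omega}\psi_n-F''[U_2,\psi_n]-\tfrac12F'''[U_1,U_1,\psi_n]\Big)+O(r^{80}).$$
Pair this identity with $\psi^*=\psi_n+O(r^{90})$. The left side gives $O(r^{500})$. Invariance of $\mathcal I_n$ gives $\langle\mathcal N\psi_n,\psi_n\rangle=1$. The parenthesis contributes a constant plus a holomorphic function of size $O(1/\lambda)$, which defines $\gamma_n$ and $h_n$.

By symmetry of the third differential of the energy, the remaining term gives $f_n=\lambda\langle\Xi,\psi^1\rangle$. Here conjugate coefficients are continued holomorphically from the real axis. The first term of the Neumann series gives (5.3), where the $\sigma$ are the squared moduli of the coefficients of $F''(U)[e_p,\psi_n]$. By Lemma 4.1(a), this function equals
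$$2\sqrt M\,(e_0\bar e_pe_n+e_0e_p\bar e_n+\bar e_0e_pe_n)+o(1)\qquad\text{in }\mathcal A_1,$$
which proves (5.4). ∎

## 6. Small-divisor estimates for the modulated frequencies

### 6.1. The first steps

We choose $c$ and $b$, and prove Proposition 3.3 for $k\le k_*$. Constants here may depend on $N,b,c$. We discard the entry $\ell_0$ of each harmonic, and put $\mathcal B=\{|n-c|\le N_{k_*}\}$.

The rational functions $c\mapsto|c+m|^{-2}$ are linearly independent. We can thus choose $c$ so that, for all large $b$,
$$\sum\ell_n|n|^{-2}\ne0\quad\text{for all }\ell\ne0\text{ supported in }\mathcal B\cup\{b\}\text{ with }|\ell|\le L_{k_*}. \tag{6.1}$$
In particular the points of $\mathcal B\cup\{b\}$ have distinct lengths. Let $\mathcal B'$ be the finite set of lattice points having the length of a point of $\mathcal B$.

Call $\ell$ *balanced* if its entries sum to zero on each sphere centred at the origin. Let $\mathcal R$ be the set of balanced harmonics supported in $\mathcal B'$ with $|\ell|\le4$. We choose $b$ so that:

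- $|b+m-m'|\ne|b|$ for distinct $m,m'\in\mathcal B'$;
- the denominators of $G(n;b,0)$ are nonzero for $n\in\mathcal B'$;
- $\sum\ell_nG(n;b,0)\neq0$ for $\ell\in\mathcal R$.

Each condition excludes a proper algebraic set. For the last one, this is because the spheres of poles $b\cdot(b-n)=0$ are distinct.

Let $\ell$ be $k$-relevant, with $k\le k_*$. Its part outside $\mathcal B\cup\{b\}$ has length at most two.

*Unbalanced harmonics.* Put $\varepsilon=M/\lambda$. By (2.3),
$$\lambda^{-1}\omega^0\cdot\ell=\sum\ell_n\sqrt{|n|^4+2\varepsilon|n|^2}=\sum\ell_n\Big(|n|^2+\varepsilon-\frac{\varepsilon^2}{2|n|^2}\Big)+O(\varepsilon^3).$$
If $\ell$ vanishes on $\mathcal B\cup\{b\}$, then $\ell=\pm(\mathbf 1_n+\mathbf 1_{-n})$ and this sum is large. Otherwise, apart from finitely many $\ell$, conservation of momentum forces two exterior modes to be both large. Then (6.1), and the integrality of the first two coefficients, show that the sum has modulus $\gtrsim\varepsilon^2$. For each of the finitely many exceptions, the sum is a nonzero analytic function of $\varepsilon$, since distinct spheres give distinct branch points.

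Hence $|\omega^0\cdot\ell|\ge\lambda^{-C}$. The later steps change this by only $O(r_1^{0.8})$, which is exponentially small in $s$.

*Balanced harmonics.* Every entry in $\mathcal B\cup\{b\}$ must be cancelled by exterior entries. If $\ell_b\neq0$, then $\pm\ell$ is one of
$$\mathbf 1_b-\mathbf 1_n,\qquad2\cdot\mathbf 1_b-\mathbf 1_n-\mathbf 1_{n'},\qquad\mathbf 1_b-\mathbf 1_n+\mathbf 1_m-\mathbf 1_{m'},$$
with $|n|=|n'|=|b|$ and $m,m'\in\mathcal B'$. Conservation of momentum excludes all three, by strict convexity of spheres and the choice of $b$. So $\ell\in\mathcal R$. It has length four, and hence $k\ge2$.

At $I_b=0$ we have $\omega^1=\omega^0$, and $\partial_{I_b}\Omega_n^1$ is the coefficient of $I_b|z_n|^2$ after the first averaging transformation. The quartic terms contribute a function of $|n|$ and $|b|$, which cancels in $\omega^1\cdot\ell$. The cubic terms of (2.2) contribute $\lambda^{-1}MG(n;b,0)+O(\lambda^{-2})$, by the same second-order computation as in Lemma 5.1. Since $I_b\asymp r_1^{20}$,
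$$|\omega^{k-1}\cdot\ell|\gtrsim\lambda^{-1}r_1^{20}-O(r_1^{35}+r_2^{0.8})\gg r_k^{0.1}.$$
This proves Proposition 3.3 for $k\le k_*$.

### 6.2. Transversality

**Proposition 6.1.** *Let $k>k_*$, let $\ell$ be $k$-relevant, and let $\xi\in\operatorname{supp}\nu$ lie in an admissible cube of level $k-1$. There are $j\in\{k-J_1,k-J_2\}$ and probes in $S_j\setminus\{b\}$, at distance more than $N_1$ from $c$, such that at $\xi^\flat$*
$$|\partial_p(\omega^j\cdot\ell)|\ge r_j^{1/2}\qquad\text{or}\qquad|\partial_p\partial_q(\omega^j\cdot\ell)|\ge r_j^{1/2}.$$

*Proof.* We use the Schwartz–Zippel bound: on a lattice box of side $Y$, a nonconstant polynomial of degree $m$ takes a given value at a proportion at most $m/Y$ of the points.

In the first two cases we take $j=k-J_1$ and $\Gamma=\bigcup_{\ell_n\ne0}\Gamma_n$. By (5.1), $\#\Gamma\le K^{O_d(1)}$. The bound above lets us also require, without further mention, that the probes be distinct, avoid $\operatorname{supp}\ell\cup\{0,b\}$, and lie at distance more than $K$ from $c$.

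**Case 1: $K_{k-J_2}<|b|^4$.** This concerns finitely many $k$, independently of $s$. Let $\ell'$ be the restriction of $\ell$ to $S_k\cup\{0\}$. It is nonzero and takes finitely many values.

The rational functions $\sum\ell_nG(n;\cdot,\cdot)$ and $\sum\ell_n'G(n;\cdot,\cdot)$ are nonzero, since the quadrics $(n-p)\cdot(p-q)=0$ are distinct. In a box of side $K^{O_d(1)}$ about $(c,c)$, choose $(p,q)$ such that:

- all selected divisors have modulus at least $K$;
- neither rational function vanishes;
- $|(p-q)\cdot n|\ge|n|$ for the normal modes $n$ of $\ell$.

If the normal modes are large, their contribution tends to zero. Otherwise there are finitely many possibilities. So $|\sum\ell_nG(n;p,q)|$ is bounded below independently of $s$. By Proposition 5.3 and (4.1), so is $\lambda|\partial_p\partial_q(\omega\cdot\ell)|$.

From now on $K_{k-J_2}\ge|b|^4$. Put $X=K_{k-J_1}$. A mode with $|n|>X$ has generation at least $k-2J_1$. By (3.1),
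$$\sum_{|n|>X}|\ell_n|\le m_0,$$
where $m_0$ does not depend on $J_2$.

**Case 2: $\ell$ has a mode of length at most $X$.** Among these modes, choose $m_*$ maximizing $|\ell_m|\langle m\rangle^{d+1}$. Lemma 4.3 gives
$$\sum_n\ell_n\,\partial_W\omega_n[|u_{m_*}|^2]=\ell_{m_*}(1+o(1)). \tag{6.2}$$
We look for probes which single out $m_*$. Given an integer $\Delta_0$, put
$$\kappa=(\tau_1,\ \tau_1^2+1,\ \tau_1^3,\dots,\tau_1^d),\qquad q=p-\kappa,$$
$$p=m_*-\Delta_0(-\tau_1,1,0,\dots,0)+\sum_{i=2}^d\tau_i(\kappa_i\mathbf e_1-\kappa_1\mathbf e_i),$$
where $(\mathbf e_i)$ is the basis of $\mathbb Z^d$. Then $(m_*-p)\cdot(p-q)=\Delta_0$ for all $\tau$.

We determine which divisors $\mathfrak d_{\alpha,m,e}$ are constant in $\tau$. Let $a=\alpha_1+\alpha_2$.

- If $a\notin\{0,1\}$, the divisor has degree two in $\tau_2,\dots,\tau_d$.
- If $a=1$ and $m\neq0$, it has degree one in these variables.
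- If $a=1$ and $m=0$, it equals $\alpha_2(1-\alpha_2)|\kappa|^2+e$, with $\alpha_2\notin\{0,1\}$.
- If $a=0$, it equals $\alpha_2(1-\alpha_2)|\kappa|^2+2\alpha_2(m-m_*)\cdot\kappa+2\alpha_2\Delta_0+e-|m|^2$.

So the only constant divisors have $\alpha=(-1,1)$ and $m=m_*$. They equal $2\Delta_0+e-|m_*|^2$.

Take $\Delta=K^2\#\Gamma$, and choose $\Delta_0\in[\Delta,4\Delta\#\Gamma]$ so that all these constants have modulus at least $\Delta$. Then choose $\tau$ in a box of side $K^{O_d(1)}$ so that all other selected divisors have modulus at least $K^2\Delta_0$. Whenever $(m,|m|^2)\in\Gamma$,
$$G(m;p,q)=\frac2{\Delta_0}\big(\delta_{mm_*}+O(K^{-2})\big).$$
Since $|\ell|\le K$ and $K\Delta^{-2}\ll1/\Delta_0$, Proposition 5.3 and (6.2) give $\lambda|\partial_p\partial_q(\omega\cdot\ell)|\ge1/\Delta_0$.

**Case 3: all modes of $\ell$ are longer than $X$.** Now $|\ell|\le m_0$. Let $n_0$ be a shortest mode, so that $X<|n_0|\le2N_k$. We take $j=k-J_2$ and use Proposition 5.4.

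*The direction.* There is a spherical cap of radius $\gtrsim1$ on which
$$\tfrac14|n_0|\le n_0\cdot\zeta\le\tfrac12|n_0|,\qquad|n\cdot\zeta|\gtrsim|n|,\qquad|(n-n')\cdot\zeta|\gtrsim|n-n'|\qquad(n,n'\in\operatorname{supp}\ell).$$
It contains the direction $\zeta$ of a lattice vector of length at most $K^{d+1}$ which is orthogonal to no $m$ with $0<|m|\le K$.

*The poles.* For $(\iota,\iota')=(1,1),(1,-1),(-1,1),(-1,-1)$, the polynomial $\mathfrak d_{\iota,\iota',\ell'}$ has the leading part
$$-2x\,n\cdot\zeta,\qquad-2x(x-n\cdot\zeta),\qquad2(x\,n\cdot\zeta-|n|^2),\qquad-2(x^2+x\,n\cdot\zeta+|n|^2),$$
respectively. The remainder is affine in $x$ and is $O(\kappa(|x|+|n|)+1/\lambda)$, where $\kappa=\sum|\ell_m'||m|^2\le\min(K,[\ell']^{o(1)})$.

Call *centres* the nonzero roots of the leading parts, for $n\in\operatorname{supp}\ell$. They have modulus $\gtrsim|n_0|$. The roots of $\mathfrak d$ are simple and lie within $O(\kappa+1/\lambda)$ of a centre or of $0$, and $|\mathfrak d'|\gtrsim|n_0|$ there. Outside the discs of radius $R$ about these points, $\Delta_n\ge|n_0|$.

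The centre $y_0=n_0\cdot\zeta$ arises only once, and is at distance $\gtrsim1$ from all the others. Indeed the last two families have modulus at least $|n_0|\ge2y_0$.

*A test function.* Order the other centres $y_1,y_2,\dots$ by increasing distance from $y_0$, and put
$$\Theta_0(x)=\prod_{i\ge1}\Big(\frac{x-y_i}{y_0-y_i}\Big)^{2^i}.$$
Its degree $m_1$ is at most $2^{4m_0}$. Near $y_i$, the factors of larger index are bounded. The growth of those of smaller index is compensated by the $i$-th factor, since $\sum_{i'<i}2^{i'}<2^i$. Thus, for every $i\ge0$,
$$|\Theta_0(x)|\lesssim(1+|x-y_i|)^{m_1}. \tag{6.3}$$
We now fix $J_2$ so large that $R^{m_1+4}\le X$ for every possible $m_1$.

Choose $x_1\in[KR,2KR]$ with $x_1\zeta\in\mathbb Z^d$, and put $x_a=ax_1$. With a large integer $m_2$, define
$$\Theta(x)=\Theta_0(x)\,\frac{y_0^{m_1+2}\,x^{m_2}}{\prod_{a=1}^{m_1+m_2+2}(x-x_a)}.$$
This function has the following properties.

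- It is $O(x^{-2})$ at infinity, so its residues sum to zero.
- Its residues are $O(N_k^{2m_1+2})$.
- It satisfies (6.3) on the discs about the centres, and $\Theta(y_0)$ is close to $1$.
- On $|x|=R$ it is $O(N_k^{2m_1+2}K^{-m_2})$. This is at most $N_k^{-3}$ for a suitable $m_2$ independent of $N$.

*The residue computation.* Put $F=\sum\ell_n(h_n+f_n)$, and integrate $F\Theta$ over the boundary of the union of the discs.

The circle about $0$ contributes $O(N_k^{-2})$. Around the centres, the $h_n$ contribute nothing, and the remainder in (5.3) contributes $O(R^{m_1+2}|n_0|^{-2})$. The main term of (5.3) is evaluated by residues.

- The terms with $[\ell']>1$ give $o(1/|n_0|)$, by (5.4) and (6.3).
- The terms with $[\ell']=1$ and a root near $y_i\neq y_0$ give $o(1/|n_0|)$, because $\Theta(y_i)=0$.
- The only other term gives $-(2M+o(1))\,\ell_{n_0}\Theta(y_0)/y_0$.

So the integral has modulus $\gtrsim1/|n_0|$. The residue theorem, applied outside the discs, now shows that for every constant $\gamma$
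$$\Big|\sum_a(\gamma+F(x_a))\operatorname{Res}_{x_a}\Theta\Big|\gtrsim N_k^{-1}.$$
Take $\gamma=\sum\ell_n\gamma_n$. The points $x_a\zeta$ are lattice points of length between $KR$ and $K^{O_d(1)}$. By Proposition 5.4, one of them is a probe with $\lambda|\partial_p(\omega\cdot\ell)|\gtrsim N_k^{-2m_1-3}$.

In all three cases the lower bound is $r_j^{o(1)}$, which exceeds $r_j^{1/2}$. ∎

### 6.3. Proof of Proposition 3.3

Let $k>k_*$, and put $r=r_{k-1}$. Apply Proposition 6.1 at the centre of the cube. By Cauchy's estimates and the remark after (4.2), the same derivative of $\omega^{k-1}\cdot\ell$ is $\gtrsim r_j^{1/2}$ on the part of the cube in $\operatorname{supp}\nu$. All first and second derivatives in $(M,I_p,I_q)$ vary there by $O(r_j)$.

The probes satisfy $a_p^2\ge r_j^{3B}\ge100\,\delta_{k-1}$. So the conditional law of $(M,I_p,I_q)$ is comparable to normalized Lebesgue measure on a cube of side $\delta_{k-1}$. In the case of two probes, polarization gives a fixed direction in which the second derivative is $\gtrsim r_j^{1/2}$. The one-dimensional sublevel estimate now gives, for every $k$-relevant $\ell$,
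$$\nu\big(|\omega^{k-1}\cdot\ell|\le\varepsilon\ \big|\ \text{cube}\big)\le\varepsilon^{1/2}r^{-1/3}. \tag{6.4}$$

Fix the tangential part $\ell'$. First consider the harmonics with at most one normal mode, or with two of the same sign. Only $r^{-o(1)}$ of them can have a small divisor, and (6.4) disposes of these.

The others have normal part $\mathbf 1_n-\mathbf 1_{n+h}$, with $h=\pi(\ell')$. Their divisors are large unless $h\in\Lambda_0(n)$. In that case $|n|^2-|n+h|^2$ is determined by the type of $n$. By Lemma 4.4, the divisors within a type of index $i$ agree up to $O(r^{t_{i+1}})$.

Apply (6.4) to one representative of each type. Since $r_k^{0.1}\le r^{t_{d+1}}$, the total probability is at most
$$\sum_{i=0}^dr^{-dt_i-o(1)}\,r^{t_{i+1}/2}\,r^{-1/3}\le r.$$
This completes the proofs of Proposition 3.3 and Theorem 3.2. ∎

## 7. Proof of the theorems

### 7.1. The invariant tori

Let $\mathcal G$ be the set of $\xi\in\operatorname{supp}\nu$ such that $M$ is not a dyadic rational and, for every $k$:

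- $\xi$ lies in an admissible cube of level $k$;
- no $I_n$ with $n\in S_k$ is within $r_k$ of a positive multiple of $\delta_k$.

The second condition fails with probability $O(N_k^dr_k/\delta_k)$. Hence $\nu(\mathcal G)=1-o(1)$.

For $\xi\in\mathcal G$, put $V=\sum_{n\in\mathbb Z^d}\sqrt{I_n}\,e_n$. By Lemma 4.1, $\Phi^k(V)$ converges in $\ell^1$, uniformly in $\varphi$ and $\xi$, to a limit $U=\Phi^\infty(V)$. The frequencies converge too, and the residuals tend to zero. Passing to the limit in Duhamel's formula shows that $U(\varphi-t\omega)$ is a solution.

The map $\Phi^\infty-\mathrm{Id}$ is $o(1)$-Lipschitz on the flat torus, since arcs on it are comparable to chords. All actions are positive, so $U$ is injective. Our maps commute with translations and phase rotations. Undoing the substitution of §2.1 therefore gives an invariant torus of (NLS).

We now prove the decay. A monomial in a generator of step $k$ has at most $L_k$ unpaired factors, of total momentum zero. Differentiating it in $\bar v_n$ leaves either $v_n$ or a factor of index at least $|n|/L_k$. So, for every $t\ge0$, its vector field $\mathcal X$ satisfies
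$$\sup_n\langle n\rangle^t|\mathcal X_n(v)|\le r_k^{1/2}L_k^t\,\sup_n\langle n\rangle^t|v_n|. \tag{7.1}$$
The series $\sum_kr_k^{1/2}L_k^t$ converges. By Gronwall's lemma, $|U_n|\le C_t\langle n\rangle^{-t}$ for all $t<s$, and also for $t=s$ in case (U). This gives continuity in $H^{s'}$ for $s'<s-d/2$.

For the lower bound in case (U), consider the seminorm
$$|v|_*=\limsup_{|n|\to\infty}\ \sup_\varphi\,\langle n\rangle^s|v_n(\varphi)|.$$
For fixed $k$ and large $n$, the component $\mathcal X_n$ involves only normal indices within a bounded distance of $\pm n$. Hence $|\mathcal X(v)|_*\le r_k^{1/2}|v|_*$. The vector field of $\chi^0$ has seminorm zero.

Apply this to the steps $k\le k_0$, apply (7.1) to the later ones, and let $k_0\to\infty$. We get $|\Phi^\infty(v)-v|_*\le o(1)|v|_*$. Asymptotically, $\langle n\rangle^s\sqrt{I_n}$ lies between two positive constants of ratio two. Theorem 1.1 follows. ∎

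### 7.2. Measure estimate

Take $d\le3$ and the law (G). Let $\mu$ be the product of $dM$ on $[1,2]$ and of the law of $(v_n)=(a_ng_n)_{n\ne0}$. Give the actions independent uniform angles, so that $\nu$ becomes a law for $(M,v)$.

We have $\nu\ll\mu$. Indeed we have only changed finitely many coordinates and conditioned on an event of positive probability. On $\{\sum|v_n|^2<M,\ 1<M<2\}$, the measure $d\theta\otimes\mu$ is equivalent to the rescaled $\mu_s$. Our maps fix $M$ and translate $\theta$, so we may ignore $\theta$.

Let $\mathsf E=\sum a_n^{-2}|v_n|^2$. A generator $\chi$ of step $k$ is defined piecewise, on the disjoint admissible cubes. The steps from $k$ on move each action by less than $r_k$. By the definition of $\mathcal G$, our trajectories therefore do not change cube.

**Lemma 7.1.** *On the domain of $\chi$, and uniformly over its Galerkin truncations,*
$$\|\{\mathsf E,\chi\}\|_{L^{\mathsf p}(\mu)}\le C_k\,\mathsf p\quad(\mathsf p\ge2),\qquad\text{with }\sum_{k\ge0}C_k<\infty .$$

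*Proof.* Constants $C_s$ may depend on everything except $k$ and the modes. The bracket multiplies a monomial with harmonic $\ell$ by $\pm i\sum_{n\neq0}\ell_na_n^{-2}$.

First take the monomials whose unpaired indices all have length at most $10X_k$. Their two longest indices satisfy $|n_2|\ge|n_1|/L_k$. Factoring out these two variables, we bound the total contribution pointwise by
$$C_s\,r_k^{1/2}L_k^{s+1}\sum_{|n|,|n'|\le10X_k}|g_n||g_{n'}|.$$

The other monomials contain $z_n\bar z_{n'}$ with $n\ne n'$, or $z_nz_{n'}$, or a conjugate. Here $|n|>10X_k$ and $|n'\mp n|\le X_k$. Let $\mathfrak D$ be the divisor of such a monomial. By Theorem 3.2(3), and the mean value theorem for $t\mapsto t^s$,
$$a_na_{n'}\Big|\sum_{m\ne0}\ell_ma_m^{-2}\Big|\le C_sX_k^3\,\frac{1+|\mathfrak D|}{|n|^2}.$$
The coefficient of $\chi$ contains the factor $1/\mathfrak D$. Conditionally on the tangential variables, each tangential harmonic thus contributes a Gaussian chaos of order two, with coefficients at most $C_sX_k^3r_k^{-2.1}\langle P\rangle_\ell\,|n|^{-2}$. These are square summable because $d\le3$.

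Hypercontractivity gives the lemma, with $C_k=C_sX_k^{2d+3}L_k^{s+1}r_k^{1/2}$. The generator $\chi^0$ is covered by the same chaos estimate. ∎

A truncated flow preserves Lebesgue measure. If $m(t)$ is the $\mu$-measure of a compact set transported by it, Hölder's inequality gives $|m'|\le C_k\,\mathsf p\,m^{1-1/\mathsf p}$. Choosing $\mathsf p=\log(e^2/m)$, we obtain
$$\Big|\frac d{dt}\log\log\frac{e^2}{m(t)}\Big|\le eC_k .$$
If continuous maps $f_i$ converge uniformly to $f$ on a compact set $\mathcal K$, then $\mu(f(\mathcal K))\ge\limsup\mu(f_i(\mathcal K))$. We use this first to remove the truncations, and then to let $k\to\infty$. For every compact set $\mathcal K$ of points whose parameters lie in $\mathcal G$, it follows that
$$\log\frac{e^2}{\mu(\Phi^\infty(\mathcal K))}\le C_s\log\frac{e^2}{\mu(\mathcal K)}. \tag{7.2}$$

Choose a compact subset of $\mathcal G$ of positive measure. Let $\mathcal K$ be the union of the corresponding flat tori, and let $\mathcal T$ be the image of $\mathbb T\times\mathcal K$ under $\Phi^\infty$, expressed in the original variables. By §7.1, it is a union of full-dimensional invariant tori and is compact in $H^{s'}$. By (7.2), $\mu_s(\mathcal T)>0$.

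Finally, the restriction of $d\theta\otimes\nu$ to $\mathbb T\times\mathcal K$ is invariant under rotations of the angles. Its image under $\Phi^\infty$ is therefore invariant under the flow. By (7.2) and inner regularity, this image gives no mass to $\mu_s$-null sets. Normalizing it completes the proof of Theorem 1.2. ∎
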